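\documentclass[12pt,reqno]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage{enumerate}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{conj}[thm]{Conjecture}
\theoremstyle{remark}
\newtheorem{remark}[thm]{Remark}
\numberwithin{equation}{section}

\def\le{\leqslant}
\def\ge{\geqslant}
\newcommand{\eps}{\varepsilon}
\newcommand{\Z}{\mathbb Z}
\newcommand{\N}{\mathbb N}
\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}
\newcommand{\T}{\mathbb T}
\newcommand{\E}{\mathbb E}
\newcommand{\bP}{\mathbb P}
\newcommand{\cA}{\mathcal A}
\newcommand{\cB}{\mathcal B}
\newcommand{\cD}{\mathcal D}
\newcommand{\cF}{\mathcal F}
\newcommand{\cG}{\mathcal G}
\newcommand{\cH}{\mathcal H}
\newcommand{\cI}{\mathcal I}
\newcommand{\cL}{\mathcal L}
\newcommand{\cM}{\mathcal M}
\newcommand{\cN}{\mathcal N}
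\newcommand{\cP}{\mathcal P}
\newcommand{\cR}{\mathcal R}
\newcommand{\cS}{\mathcal S}
\newcommand{\cW}{\mathcal W}
\DeclareMathOperator{\den}{den}
\renewcommand{\Re}{\operatorname{Re}}

\begin{document}

\title[An asymptotic count of rationals in Cantor sets]{An asymptotic formula for the number of rationals in missing-digit Cantor sets}
\author{Claude}
\date{Autonomous unpublished manuscript}
\keywords{rational points, Cantor sets, exponential sums, multiplicative orders}

\begin{abstract}
We prove an asymptotic formula for the number of rationals of bounded height in the middle-third Cantor set. We do the same for every set with a single missing digit, and for every missing-digit set of dimension greater than $1/2$ whose base is not a perfect power. This sharpens an upper bound of Chow, Varj\'u and Yu to an asymptotic. The main term is that of a probabilistic model of Rahm, Solomon, Trauthwein and Weiss, corrected for one symmetry.

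The key step is an inverse theorem. For these sets, a denominator that carries nearly as many points as possible is, up to small factors, of the form $b^m\pm1$, where $b$ is the base.
\end{abstract}

\maketitle

\section{Introduction}

This paper concerns the number of rationals of bounded height in a missing-digit set. Fix an integer $b\ge3$ and a proper subset $D$ of $\{0,\dots,b-1\}$ with $|D|\ge2$. The associated \emph{missing-digit set} is
\[
K=K_{b,D}=\Big\{\sum_{j\ge1}d_jb^{-j}:d_j\in D\Big\}.
\]
Its Hausdorff dimension is $\kappa=\log|D|/\log b$, and its \emph{natural measure} $\nu$ is obtained by choosing the digits independently and uniformly from $D$. Taking $b=3$ and $D=\{0,2\}$ gives the middle-third Cantor set.

Theorems \ref{thm:cantor} and \ref{thm:main} give the asymptotic formula. Theorem \ref{thm:inverse} is the inverse theorem behind it.

\subsection*{Notation}
The symbols $\ll,\gg,\asymp$ and $O(\cdot)$ have their usual meaning. Implied constants may depend on $K$ and on parameters, such as $\eps$, that have been fixed. The letters $c,C$ stand for positive constants that may change from line to line. We put $\T=\R/\Z$ and $e(x)=e^{2\pi ix}$, and $\|x\|$ is the distance from $x$ to $\Z$. The reduced denominator of a rational $x$ is $\den(x)$, and $x$ is \emph{periodic} if $\den(x)$ is coprime to $b$. We write $s\mid b^\infty$ if $s$ divides a power of $b$. The letters $p,r$ denote primes.

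\subsection{The counting problem}
Let $\cN_K(T)$ be the number of rationals $x\in K$ with $\den(x)\le T$, and let $\cP_K(T)$ be the number of these that are periodic. Broderick, Fishman and Reich \cite{BFR} made the following prediction for the middle-third Cantor set. The general form is \cite[Conjecture 1.1]{CVY}.

\begin{conj}\label{conj}
For every $\eps>0$, we have $\cN_K(T)\ll T^{\kappa+\eps}$.
\end{conj}

The elementary bounds are $T^\kappa\log T\ll\cN_K(T)\ll T^{2\kappa}$, see \cite{RSTW,Sch}. Chow, Varj\'u and Yu \cite[Theorem 1.2]{CVY} proved that
\begin{equation}\label{eq:CVY}
\cN_K(T)\ll T^{2\kappa-c}
\end{equation}
when $|D|=b-1$ and $b\ge5$, and for two sets in base $4$. Their method requires the Fourier $\ell^1$ dimension of $\nu$ to exceed $1/2$. This forces $\kappa>1/2$, and it fails for the middle-third set. There has since been much progress on rationals \emph{near} self-similar sets, for approximation exponents close to $2$, see \cite{BHZ,Chen,HL}. For rationals \emph{in} $K$, Daviaud \cite{Dav} showed that only $T^{o(1)}$ denominators up to $T$ with boundedly many prime factors can occur.

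Rahm, Solomon, Trauthwein and Weiss \cite{RSTW} proposed a probabilistic model for the periodic points of the middle-third set. They also noticed that symmetries of digit strings make the model inaccurate for some denominators, such as $3^m+1$. Our first result shows that the model gives the true asymptotic once a single symmetry is taken into account.

\begin{thm}[Main Theorem 1]\label{thm:cantor}
Let $K$ be the middle-third Cantor set, and put
\[
a(q)=\sum_{\substack{m\ge1\\ (3^m-1)/q\,\in\,2\Z}}\frac{2^{m+1}}{3^m-1}
\;+\sum_{\substack{m\ge1\\ (3^m+1)/q\,\in\,2\Z+1}}\frac{2^{m+1}}{3^m+1}.
\]
Then, as $T\to\infty$,
\[
\cP_K(T)\sim\sum_{q\le T}a(q)\varphi(q),\qquad
\cN_K(T)\sim\sum_{q\le T}a(q)\varphi(q)\,2^{\lfloor\log_3(T/q)\rfloor}.
\]
\end{thm}

We now describe the main term in general. Let
\[
\cW_m=\Big\{\sum_{0\le j<m}d_jb^j:d_j\in D\Big\},\qquad \Delta=\gcd(D-D),
\]
so that $\cW_m$ lies in a single residue class modulo $\Delta$. Put $u_1=0$ and $u_{-1}=\min K+\max K$. Let $\cS$ be the set of $\lambda\in\{1,-1\}$ with $\lambda K+u_\lambda=K$. For $\lambda\in\cS$ and $W\in\cW_m$, the number
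\begin{equation}\label{eq:xW}
x_W=\frac{W+u_\lambda}{b^m-\lambda}
\end{equation}
lies in $K$, since it is fixed by the contraction $x\mapsto(W+\lambda x+u_\lambda)/b^m$ of $K$. It is periodic, because $(b-1)u_\lambda\in\Z$.

The model treats $W$ as a random member of its residue class modulo $\Delta$. Let $\pi_{m,\lambda}(T)$ be the relative density, within this class, of the integers $W$ for which \eqref{eq:xW} has denominator at most $T$. Define
\[
M(T)=\sum_{\lambda\in\cS}\sum_{m\ge1}|D|^m\pi_{m,\lambda}(T).
\]
To account for preperiods, for $s\mid b^j$ we put
\[
\alpha(s)=|D|^{-j}\,\#\{(W,W')\in\cW_j^2:\den((W-W')/b^j)=s\}.
\]
This does not depend on $j$. If $b$ is prime, then $\alpha(1)=1$ and $\alpha(b^j)=|D|^j-|D|^{j-1}$ for $j\ge1$.

Finally, we exclude sets that are self-similar in a smaller base. Let $\cR$ be the set of integers $\lambda$ with $1\le|\lambda|<b$ and $\log|\lambda|/\log b\in\Q$. We call $K$ \emph{primitive} if there are no $\lambda\in\cR\setminus\{\pm1\}$ and $u\in\R$ with $\lambda K+u\subset K$ modulo $1$. This is automatic if $b$ is not a perfect power. It also holds whenever $|D|=b-1$, by Lemma \ref{lem:primitive}.

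\begin{thm}[Main Theorem 2]\label{thm:main}
Let $K$ be primitive, with $\kappa>1/2$. Then the following hold as $T\to\infty$.
\begin{enumerate}[(a)]
\item There is $c>0$ such that $\cP_K(T)=M(T)\big(1+O(\exp(-(\log T)^c))\big)$.
\item We have $\cN_K(T)\sim\sum_{s\mid b^\infty}\alpha(s)M(T/s)$.
\end{enumerate}
\end{thm}

This covers every set for which \eqref{eq:CVY} was proved in \cite{CVY}. The main term depends on the factorisations of the numbers $b^m\pm1$. Estimating it gives a quantitative form of Conjecture \ref{conj}, and shows that $T^\eps$ cannot be replaced by a power of $\log T$.

\begin{cor}\label{cor}
Let $K$ be primitive, with $\kappa>1/2$, and let $\eps>0$. For large $T$,
\[
T^\kappa\exp\big((\log\log T)^{3/2}\big)\le\cN_K(T)\le T^\kappa\exp\big((\log T)^{2\kappa-1+\eps}\big).
\]
\end{cor}

\subsection{Popular denominators}
For $q$ coprime to $b$, let $\rho(q)$ be the number of $x\in K$ with $\den(x)=q$. These points are $1/q$-separated, so $\rho(q)\ll q^\kappa$. An asymptotic formula requires us to identify the denominators for which this bound is nearly attained. The next two results hold for every missing-digit set.

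\begin{thm}[Main Theorem 3]\label{thm:inverse}
For every $\eps>0$ there is $\delta>0$ with the following property. If $q$ is sufficiently large and coprime to $b$, and $\rho(q)\ge q^{\kappa-\delta}$, then
\[
vq=g(b^m-\lambda)
\]
for some $\lambda\in\cR$ and $m,v,g\in\N$ with $v,g\le q^\eps$.
\end{thm}

The remaining denominators are handled by counting them. Call $\theta\ge0$ \emph{admissible} if, for every $\eps>0$ and uniformly in $d$, there are $O(P^{\theta+\eps})$ primes $p\le P$ modulo which $b$ has order $d$. Such primes divide $b^d-1$ and are congruent to $1$ modulo $d$, so there are $O(\min\{d,P/d\})$ of them. Thus $\theta=1/2$ is admissible.

\begin{thm}\label{thm:count}
Let $\theta$ be admissible, let $\eps>0$, and let $1\le V\le T$. There are $O(T^\eps(T/V)^\theta)$ integers $q\le T$, coprime to $b$, with $\rho(q)\ge V^\kappa$.
\end{thm}

If $\kappa>\theta$, then summing over dyadic $V$ shows that for each $\delta>0$ there is $c>0$ with
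\begin{equation}\label{eq:unpopular}
\sum_{\substack{q\le T\\ \rho(q)\le T^{\kappa-\delta}}}\rho(q)\ll T^{\kappa-c}.
\end{equation}

\begin{remark}
We have not been able to prove the asymptotic formula for $\kappa\le1/2$, nor Conjecture \ref{conj} for $\kappa<1/2$. The hypothesis $\kappa>1/2$ enters the proof of Theorem \ref{thm:main} only through \eqref{eq:unpopular}, so that theorem holds whenever $\kappa$ exceeds an admissible $\theta$. If $b^d-1$ has $d^{o(1)}$ distinct prime factors, as is expected, then $\theta=0$ is admissible and the restriction on $\kappa$ disappears.
\end{remark}

\subsection{Organisation of the paper}
We collect some tools in \S\ref{sec:prelim}. Theorem \ref{thm:count} is proved in \S\ref{sec:count}, and Theorem \ref{thm:inverse} in \S\ref{sec:inverse}; these two sections are independent. In \S\ref{sec:periodic} we combine them to count periodic points. In \S\ref{sec:all} we pass to all rationals and deduce the remaining statements.

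\section{Preliminaries}\label{sec:prelim}

\subsection{The set $K$}
An interval of radius $\eta\le1$ centred on $K$ has $\nu$-measure $\asymp\eta^\kappa$. Hence a $\delta$-separated subset of $K$ of diameter at most $\eta$, where $\eta\ge\delta$, has $O((\eta/\delta)^\kappa)$ elements.

A \emph{cylinder of level $j$} is the set of points of $K$ having an expansion over $D$ that begins with a given word of length $j$. A \emph{gap} is a bounded component of $\R\setminus K$. Every gap lies between two adjacent subcylinders of a cylinder of some level $l$. Its length is then at most $b^{-l}$, and its left and right endpoints lie in
\begin{equation}\label{eq:gaps}
b^{-l-1}(\Z+\max K)\qquad\text{and}\qquad b^{-l-1}(\Z+\min K)
\end{equation}
respectively. Both $\min K$ and $\max K$ lie in $(b-1)^{-1}\Z$.

We also write $K$ for its image in $\T$, where $bK=K$. This image misses an arc. By the Erd\H os--Tur\'an inequality, there are $A\in\N$ and $c_0>0$ such that every probability measure $\mu$ on $K$ satisfies
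\begin{equation}\label{eq:bias}
\max_{1\le a\le A}|\hat\mu(a)|\ge c_0.
\end{equation}

\subsection{Balanced digits}
For $z\in\T$ and $t\ge0$, let $z_t\in[-1/2,1/2)$ represent $b^tz$. The \emph{balanced digit} of $z$ in position $t$ is the integer $bz_t-z_{t+1}\in[-b,b]$. If it is non-zero, then $\|b^tz\|\ge1/(2b)$. Two points with the same first $k$ balanced digits are less than $b^{-k}$ apart.

Let $w_k(z)$ be the number of non-zero balanced digits in positions $0\le t<k$. As in the Erd\H os--Kahane argument, we will use that for $1\le w\le k$ there are at most $(2ebk/w)^w$ strings of $k$ balanced digits with at most $w$ non-zero entries.

\subsection{Biased fractions}
For $q$ coprime to $b$, let $\ell(q)$ be the order of $b$ modulo $q$, and let $G_q=q^{-1}\Z/\Z$. For $x\in G_q$ put
\[
\eta(x)=\frac1{\ell(q)}\sum_{0\le t<\ell(q)}e(b^tx),
\]
which does not depend on the choice of $q$. Define
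\[
\cB_\gamma(q)=\{x\in G_q:\Re\eta(x)\ge\gamma\}.
\]
The following is due to Bourgain \cite{Bou} for general moduli, and to Bourgain, Glibichuk and Konyagin \cite{BGK} for primes.

\begin{thm}\label{thm:Bourgain}
Fix $\eps>0$, and let $x$ be periodic with denominator $q$, where $\ell(q)>q^\eps$. Then $\eta(x)\to0$ as $q\to\infty$, uniformly in $x$. If $q$ is a large prime, then $|\eta(x)|\le q^{-\delta}$ for some $\delta=\delta(\eps)>0$.
\end{thm}

The next consequence was observed in \cite[\S6.2]{RSTW}; see also \cite{Dav}.

\begin{lem}\label{lem:period}
If $\rho(q)>0$, then $\ell(q)\ll q^\eps$ for every $\eps>0$.
\end{lem}

\begin{proof}
Let $x\in K$ have denominator $q$. Applying \eqref{eq:bias} to its orbit gives $a\le A$ with $|\eta(ax)|\ge c_0$. The denominator $q_1$ of $ax$ satisfies $q/A\le q_1\le q$ and $\ell(q)\le A\ell(q_1)$. Now use Theorem \ref{thm:Bourgain}.
\end{proof}

\subsection{Two counting devices}
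A subset of a product $E_1\times\dots\times E_k$ of finite sets is \emph{regular}, with \emph{branching numbers} $R_1,\dots,R_k$, if each of its prefixes of length $i-1$ has exactly $R_i$ continuations to a prefix of length $i$. The following pigeonholing is standard in the work of Bourgain.

\begin{lem}\label{lem:regular}
Every non-empty $X\subset E_1\times\dots\times E_k$ has a regular subset of size at least $|X|/\prod_i2\log_2(2|E_i|)$.
\end{lem}

\begin{proof}
For $i=k,\dots,1$ in turn, sort the prefixes of length $i-1$ into dyadic classes by their number of continuations. Keep the class accounting for the most elements, and trim each of its prefixes to the same power of two.
\end{proof}

We also use Rankin's bound. For $\sigma>0$, the number of integers up to $U$ composed of primes from a set $\cA$ is at most $U^\sigma\prod_{p\in\cA}(1-p^{-\sigma})^{-1}$.

\section{Counting denominators}\label{sec:count}

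Here we prove Theorem \ref{thm:count}. Fix $\eps\in(0,1/10)$, let $T$ be large, and write
\[
n=\log T,\qquad\cL=\log\log T.
\]
A quantity is \emph{negligible} if it is at most $\exp(O(n\cL^{-\eps/10}))$. A product of $O(\log\cL)$ negligible quantities is $T^{o(1)}$.

An integer up to $T$ has at most $n/\cL$ prime factors exceeding $n$. So, given at most $ne^{4\sqrt\cL}$ primes that all exceed $n$, the number of integers up to $T$ composed of them is at most
\begin{equation}\label{eq:divisors}
\cD=\exp\big(O(n/\sqrt\cL)\big).
\end{equation}

The plan is to reveal the prime factors of $q$ from the largest down. In \S\ref{ss:many} and \S\ref{ss:free} we show that primes with product about $V$ can be revealed at negligible cost. In \S\ref{ss:orders} we control the orders $\ell(p)$, so that every other prime $p$ costs only about $p^\theta$.

\subsection{Producing biased fractions}\label{ss:many}
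The first lemma is an instance of the growth of dimension under convolution, in the spirit of \cite{LMP,Hoc}.

\begin{lem}\label{lem:growth}
There is $\gamma>0$, depending only on $K$ and $\eps$, such that $|\cB_\gamma(q)|\gg q^{-\eps}\rho(q)^{1/\kappa}$ for all $q$ coprime to $b$.
\end{lem}

\begin{proof}
Assume $\rho(q)>0$. By \eqref{eq:bias}, there are $a\le A$ and $\gg\rho(q)$ points $x\in K$ of denominator $q$ for which the numbers $\eta(ax)$ have modulus at least $c_0$ and lie in one quadrant.

Let $B$ be a large integer, and let $k$ be least with $b^{Bk}>q$. Encode $x$ by the integer $W(x)\in\cW_{Bk}$ formed by its first $Bk$ digits. Regard $W(x)$ as a sequence of $k$ blocks in $\cW_B$, starting with the least significant. Lemma \ref{lem:regular} gives a regular set $X$ of these points with $|X|\gg(CB)^{-k}\rho(q)$. Here and below, $C$ is independent of $B$.

Let $J$ be large in terms of $B$, let $x_1,\dots,x_{2J}$ be independent and uniform in $X$, and put $S=\sum_j(-1)^jx_j$. Then
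\[
\E\,\eta(aS)=\frac1{\ell(q)}\sum_{t<\ell(q)}|\E\,e(ab^tx_1)|^{2J}\ge|\E\,\eta(ax_1)|^{2J}\ge(c_0/2)^{2J}=:2\gamma.
\]
Hence $aS\in\cB_\gamma(q)$ with probability at least $\gamma$.

The value of $aS$ modulo $1$ determines $\sum_j(-1)^jW(x_j)$ up to $O_J(1)$ possibilities. We bound the probability that this sum takes a given value. Condition on the first $i-1$ blocks of every $x_j$. The $i$th blocks are then independent and uniform on subsets of $\cW_B$ of size $R_i$, and their alternating sum is prescribed modulo $b^B$.

As $J$ is large, some subset $E$ occurs many times with the same sign. High convolution powers of the uniform measure on $E$ are nearly uniform on a coset of the subgroup of $\Z/b^B\Z$ generated by $E-E$. If this subgroup has order $s$, then the conditional probability is at most $2/s$. The points $(w+\min K)/b^B\in K$ with $w\in E$ are $1/s$-separated, so $R_i\le Cs^\kappa$.

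The total probability is therefore at most $\prod_iCR_i^{-1/\kappa}=C^k|X|^{-1/\kappa}$. Thus $|\cB_\gamma(q)|\gg_B(CB)^{-Ck}\rho(q)^{1/\kappa}$, and we take $B$ large in terms of $\eps$.
\end{proof}

\subsection{Primes determined by the others}\label{ss:free}
Let $Qs$ be coprime to $b$. We say that $s$ is \emph{$\gamma$-saturated over $Q$} if $\cB_\gamma(Qs)$ meets at least $\gamma s$ of the $s$ cosets of $G_Q$ in $G_{Qs}$.

\begin{lem}\label{lem:free}
For each $\gamma\in(0,1)$ there is $\gamma'>0$ such that the following holds for large $T$. Let $q\le T$ be coprime to $b$, and let $\cA$ be a set of primes $p\mid q$ with $p>n$ and $\ell(p)>p^\eps$. Then there is $\cF\subset\cA$ with these properties.
\begin{enumerate}[(i)]
\item The product of the primes in $\cA\setminus\cF$ is at most $T^{2\eps}q/|\cB_\gamma(q)|$.
\item If $y>0$ and $\prod_{p\in\cA,\,p>y}p=Qs$, with $s$ composed of primes in $\cF$, then $s$ is $\gamma'$-saturated over $Q$.
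\end{enumerate}
\end{lem}

\begin{proof}
Let $p_1<\dots<p_k$ be the elements of $\cA$, and let $q_*$ be their product. Some coset $x_0+G_{q_*}$ contains at least $|\cB_\gamma(q)|q_*/q$ points of $\cB_\gamma(q)$. Write these as $x_0+\sum_ia_i/p_i$, with coordinates $a_i\in\Z/p_i\Z$. Since $p_i>n$, Lemma \ref{lem:regular} gives a regular subset with
\[
R_1\cdots R_k\ge T^{-\eps}|\cB_\gamma(q)|q_*/q.
\]
Then (i) holds with $\cF=\{p_i:R_i\ge p_i^\eps\}$.

For (ii), let $X$ be a non-empty part of the regular set on which the coordinates with $p_i\le y$ take prescribed values. Let $J$ be large in terms of $\eps$. Choose $x_j,x_j'\in X$, and $h_j$ in the group generated by $b$ modulo $q$, all independently and uniformly. Put
\[
S=\sum_{j\le J}h_j(x_j-x_j')\in G_{Qs}.
\]
The law of $S$ is invariant under multiplication by $b$, so
\[
\E\,\eta(S)=\E\,e(S)=\big(\E_h|\E_x e(hx)|^2\big)^J\ge\gamma^{2J}=:4\gamma'.
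\]
Hence $S\in\cB_{\gamma'}(Qs)$ with probability at least $2\gamma'$. It now suffices to show that the coordinates of $S$ at the primes dividing $s$ are jointly within $o(1)$ of uniform in total variation.

Let $p=p_i$ divide $s$. Condition on all $h_j$, all $x_j'$, and the first $i-1$ coordinates of all $x_j$. This fixes the first $i-1$ coordinates of $S$. The $i$th coordinate of $x_j$ then has a law $\mu_j$ that is uniform on $R_i\ge p^\eps$ residues. For $a\not\equiv0\pmod p$, expanding the square and using Theorem \ref{thm:Bourgain} gives
\[
\E_{h_j}|\hat\mu_j(ah_j)|^2\le p^{-\eps}+p^{-\delta}.
\]
The $\mu_j$ and $h_j$ are all independent. By Cauchy--Schwarz and Parseval, the conditional law of the $i$th coordinate of $S$ is on average within
\[
\big(p(p^{-\eps}+p^{-\delta})^J\big)^{1/2}\le p^{-2}
\]
of uniform. These errors add up to at most $\sum_{p>n}p^{-2}=o(1)$.
\end{proof}

The next lemma averages over the modulus by counting the divisors of a random sum of powers of $b$. This idea is familiar from the study of the Chung--Diaconis--Graham process \cite{CDG,EV}.

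\begin{lem}\label{lem:saturated}
Fix $\gamma\in(0,1)$. For any $Q$ coprime to $b$, there are negligibly many $s\le T/Q$ that are $\gamma$-saturated over $Q$ and have no prime factor up to $n$.
\end{lem}

\begin{proof}
Put $k=\lceil n/\sqrt\cL\rceil$ and $L=\lceil ne^{3\sqrt\cL}\rceil$. Let $\xi=\sum_{i\le2k}(-1)^ib^{t_i}$, where the $t_i$ are independent and uniform in $\{0,\dots,L-1\}$. Then
\[
\E\,e(\xi x)=|F(x)|^{2k},\qquad F(x)=\frac1L\sum_{t<L}e(b^tx).
\]
Zygmund's inequality for lacunary series \cite[Chapter V, \S8]{Zyg} states that $\|F\|_{2k}\ll\sqrt k\,\|F\|_2$. Hence $\bP(\xi=0)\le(Ck/L)^k\le T^{-3}$.

Let $s$ be as in the statement, and choose a set $X\subset\cB_\gamma(Qs)$ of at least $\gamma s$ points in distinct cosets of $G_Q$. Let $h$ be a uniformly random power of $b$ modulo $Qs$. Multiplication by $h$ permutes the cosets, and $\E_hF(hx+y)=\eta(x)F(y)$. By Jensen's inequality,
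\begin{align*}
Qs\,\bP(Qs\mid\xi)=\sum_{x\in G_{Qs}}|F(x)|^{2k}
&\ge\sum_{x\in X}\sum_{y\in G_Q}\E_h|F(hx+y)|^{2k}\\
&\ge\gamma^{2k+1}s\sum_{y\in G_Q}|F(y)|^{2k}=\gamma^{2k+1}Qs\,\bP(Q\mid\xi).
\end{align*}
The term $y=0$ shows that $\bP(Q\mid\xi)\ge1/T$. So, conditionally on $Q$ dividing $\xi$, the probability that $\xi$ is a non-zero multiple of $s$ is at least $\gamma^{2k+1}/2$.

A non-zero $\xi$ has $O(L)$ prime factors, so it is divisible by at most $\cD$ of our integers $s$, by \eqref{eq:divisors}. There are therefore at most $2\gamma^{-2k-1}\cD$ of them.
\end{proof}

\subsection{Controlling the orders}\label{ss:orders}
Let $q'$ be coprime to $b$, and let $R$ be a set of primes. We write $q'[R]$ for the largest divisor of $q'$ composed of primes $p$ such that $\ell(p)$ has a prime factor in $R$. We abbreviate $q'[\{r\}]$ to $q'[r]$.

\begin{prop}\label{prop:decouple}
Fix $\ell,Q\le T$, a number $Y\ge\cL^\eps$, and a set $R$ of prime factors of $\ell$. Consider the integers $q=Qq'\le T$ with $\rho(q)>0$ and $\ell(q)=\ell$, such that $q'$ is coprime to $Q\ell$, has no prime factor up to $n$, and satisfies
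\begin{equation}\label{eq:light}
\max_{r\in R}\log q'[r]\le n/Y,\qquad\sum_{r\in R}\log q'[r]\le nY^{1/10}.
\end{equation}
Then $q'[R]$ takes negligibly many values.
\end{prop}

\begin{proof}
We may assume $Y\le n$, since otherwise $q'[R]=1$. For each value of $q'[R]$, choose one corresponding $q$ and one $x\in K$ with denominator $q$. Let $X$ be the set of these points. We are free to shrink $X$ by negligible factors.

\emph{Step 1: separating the primes.}
Colour $R$ at random with $B=\lceil Y^{1/2}\rceil$ colours. Say that $p$ \emph{clashes} if $\ell(p)$ is divisible by two elements of $R$ of the same colour. If $\ell(p)$ has $\mu_p$ prime factors in $R$, this has probability at most $\min\{1,\mu_p^2/B\}\le\mu_pB^{-1/2}$. By \eqref{eq:light}, the logarithm of the clashing part of $q'$ has mean at most $nY^{-3/20}$. So we can fix a colouring for which it is at most $2nY^{-3/20}$ on at least half of $X$. After shrinking $X$, the clashing part is constant, and we absorb it into $Q$. We may thus assume that no prime factor of any $q'$ clashes.

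Write each $x\in X$ as $y+z$ modulo $1$, with $y\in G_Q$ and $\den(z)=q'$. For $r\in R$ let $h_r=b^{d_r}$, where $d_r$ is the largest divisor of $\ell$ coprime to $r$. If $p^e\mid q'$, then $\ell(p^e)=\ell(p)$, because their ratio is a power of $p$ dividing $\ell$. It follows that $(h_r-1)z$ has denominator exactly $q'[r]$, and that $(h_r-1)(h_{r'}-1)z=0$ for distinct $r,r'$ of the same colour.

Let $R_1,\dots,R_B$ be the colour classes. For $\sigma\subset R_i$ put $h_\sigma=\prod_{r\in\sigma}h_r$. We have shown that
\begin{equation}\label{eq:cube}
h_\sigma z=z+\sum_{r\in\sigma}(h_r-1)z.
\end{equation}

\emph{Step 2: a random frequency.}
Put
\[
I=\lfloor\min\{Y^{1/8},\cL^2\}\rfloor,\qquad J=I^2,\qquad k=\lceil5Jn/Y\rceil,
\]
so that $JBk\ll n$. Let $i\le B$ and $0\le t<k$. All the points $b^th_\sigma x$ lie in $K$. By \eqref{eq:bias}, there is $a_{i,t}\le A$ such that
\[
\big|\E_{\sigma\subset R_i}\,e(a_{i,t}b^th_\sigma x)\big|\ge c_0.
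\]
Since $A^{Bk}$ is negligible, we may assume that the $a_{i,t}$ do not depend on $x\in X$. Let
\[
\xi=\sum_{i,t}a_{i,t}b^th_{\sigma_{i,t}},
\]
where the sets $\sigma_{i,t}\subset R_i$ are independent and uniform. The numbers $\E_\xi e(\xi x)$ have modulus at least $c_0^{Bk}$, and we may assume that they lie in one quadrant.

Let $x_1,\dots,x_{2J}$ be independent and uniform in $X$, with $x_j=y_j+z_j$ as above. Put
\[
S=\sum_j(-1)^jx_j,\qquad Z_r=(h_r-1)\sum_j(-1)^jz_j,
\]
and let $\Omega$ be the event that $\sum_j(-1)^jy_j=0$. Detecting $\Omega$ by characters and keeping only the term $u=0$, we get
\[
\E\big(e(\xi S)1_\Omega\big)=\frac1Q\sum_{u=0}^{Q-1}\E_\xi\big|\E_xe(\xi x+uy)\big|^{2J}
\ge\frac1Q\Big(\frac{c_0^{Bk}}2\Big)^{2J}\ge2T^{-C}.
\]
On $\Omega$, the identity \eqref{eq:cube} gives
\[
|\E_\xi e(\xi S)|=\prod_{i,t}\prod_{r\in R_i}|\cos(\pi a_{i,t}b^tZ_r)|.
\]
So this product is at least $T^{-C}$ with probability at least $T^{-C}$. If $A!Z_r$ has a non-zero balanced digit in position $t$, then the corresponding factor is at most $1-c$. Therefore, with probability at least $T^{-C}$,
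\begin{equation}\label{eq:sparse}
\sum_{r\in R}w_k(A!Z_r)\ll n.
\end{equation}

\emph{Step 3: a likely value.}
We count the tuples $(Z_r)_{r\in R}$ that can occur and satisfy \eqref{eq:sparse}. Let $k_r$ be least with $b^{k_r}>\den(Z_r)^2$. By \eqref{eq:light}, we have $k_r\le k$ and $\sum_rk_r\ll JnY^{1/10}\le nY$. As $|R|\ll n/\cL$, there are $e^{O(n)}$ choices for the $k_r$.

Since $\den(Z_r)$ is coprime to $A!$, the fraction $Z_r$ is determined by $k_r$ and the first $k_r$ balanced digits of $A!Z_r$. These digits form a string of length $O(nY)$ with $O(n)$ non-zero entries. There are thus $\exp(O(n\log Y))$ tuples, and one of them, say $\mathbf Z$, satisfies
\begin{equation}\label{eq:likely}
\bP\big((Z_r)=\mathbf Z\big)\ge\exp(-O(n\log Y)).
\end{equation}

\emph{Step 4: no value is too likely.}
Let $f_j$ be the value of $q'[R]$ attached to $x_j$; it determines $x_j$. Let $P\le T^{2J}$ be the product of the primes dividing the denominators in $\mathbf Z$. Suppose that $(Z_r)=\mathbf Z$. A prime dividing exactly one $f_j$ divides some $\den(Z_r)$. So every prime factor of $f_j$ divides either $P$ or another $f_i$.

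For a set $\cI$ of $I$ indices and $j\in\cI$, let $v_j$ be the largest divisor of $f_j$ coprime to $P\prod_{i\notin\cI}f_i$. A uniformly random $\cI$ contains two given indices with probability at most $(I/2J)^2=1/(4J)$. Hence $\sum_{j\in\cI}\log v_j$ has mean at most $n$, and $\prod_{j\in\cI}v_j\le T$ for some $\cI$.

Now choose in turn the set $\cI$, the $f_i$ with $i\notin\cI$, the $v_j$, and the quotients $f_j/v_j$. Using \eqref{eq:divisors} for the last step, the number of tuples $(x_j)$ with $(Z_r)=\mathbf Z$ is at most
\[
4^J\cdot|X|^{2J-I}\cdot T(1+n)^I\cdot\cD^I\le T^2|X|^{2J}(\cD/|X|)^I.
\]
Comparison with \eqref{eq:likely} gives $|X|\le\cD\exp(O(n\log Y/I))$, which is negligible.
\end{proof}

\subsection{Completing the count}

\begin{proof}[Proof of Theorem \ref{thm:count}]
Let $q\le T$ satisfy $\rho(q)\ge V^\kappa$. We reveal $q$ in stages, and multiply the numbers of possibilities. First reveal $\ell=\ell(q)$. By Lemma \ref{lem:period}, there are $O(T^\eps)$ choices.

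Call $p$ \emph{exceptional} if $p\le n$, or $p\mid\ell$, or $\ell(p)\le p^\eps$. There are $O(n)$ primes of the first two kinds, and $O(P^{2\eps})$ primes up to $P$ of the third. By Rankin's bound with $\sigma=3\eps$, there are $O(T^{4\eps})$ choices for the part of $q$ composed of exceptional primes. Reveal this part.

Let $\cA$ be the set of the other prime factors of $q$. Take $\gamma$ from Lemma \ref{lem:growth}, and then $\cF$ from Lemma \ref{lem:free}. Thus
\begin{equation}\label{eq:costly}
\prod_{p\in\cA\setminus\cF}p\ll T^{1+3\eps}/V.
\end{equation}

The primes in $(n,T]$ fall into $O(\log\cL)$ \emph{levels}
\[
\Lambda<\log p\le\Lambda^{1+\eps},\qquad\Lambda=\cL^{(1+\eps)^i}\quad(i\ge0).
\]
We treat these from the top down. At any moment $q=Qq'$ with $\gcd(Q,q')=1$, where $Q$ is the part revealed so far. On reaching the level $\Lambda$, every $p\mid q'$ is unexceptional and has $\log p\le\Lambda^{1+\eps}$. As $\ell(p)$ has at most $2\log p$ prime factors,
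\begin{equation}\label{eq:total}
\sum_{r\mid\ell}\log q'[r]\le2n\Lambda^{1+\eps}.
\end{equation}
Reveal the set $\cH$ of $r\mid\ell$ with $\log q'[r]>n/\Lambda^\eps$, and note that $|\cH|\le2\Lambda^{1+2\eps}$. Since $\ell$ has $O(n/\cL)$ prime factors, there are negligibly many choices for any set of them.

\emph{Primes whose order has a factor outside $\cH$.}
We proceed in rounds, starting with $Y=\Lambda^\eps$. At the start of each round, $\log q'[r]\le n/Y$ for all $r\notin\cH$.

Suppose that $Y^{1/10}<2\Lambda^{1+\eps}$. Build a set $R$ by adding primes $r\notin\cH$ for as long as one of them increases $\log q'[R]$ by more than $n/Y^{11/10}$. Then $|R|\le Y^{11/10}$, so \eqref{eq:light} holds. Reveal $R$ and $q'[R]$, at negligible cost by Proposition \ref{prop:decouple}, and move $q'[R]$ into $Q$. We can now start a new round with $Y^{11/10}$ in place of $Y$.

After $O(1)$ rounds, $Y^{1/10}\ge2\Lambda^{1+\eps}$. By \eqref{eq:total}, we can then apply the proposition with $R$ the set of all $r\mid\ell$ outside $\cH$. After this last round, $\ell(p)$ is composed of primes in $\cH$ for every $p\mid q'$.

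\emph{The remaining primes of the level.}
For $P\ge e^\Lambda$, Rankin's bound shows that the number of integers up to $P$ composed of primes in $\cH$ is at most
\[
P^{3\eps}\exp\big(O(|\cH|^{1-3\eps})\big)\le P^{3\eps}\exp\big(O(\Lambda^{1-\eps})\big)\le P^{4\eps}.
\]
So the prime factors of $q'$ in this level belong to a known set with $O(P^{\theta+5\eps})$ elements up to $P$, for every $P$. Let $f_\Lambda$ be the product of those prime factors that are not in $\cF$. By Rankin's bound again, there are $O(U^{\theta+6\eps})$ choices with $f_\Lambda\le U$. Reveal $f_\Lambda$.

Let $s$ be the product of the other prime factors of $q'$ in this level. By Lemma \ref{lem:free}(ii) with $y=e^\Lambda$, it is $\gamma'$-saturated over an integer that we already know. Lemma \ref{lem:saturated} leaves negligibly many choices for $s$. By \eqref{eq:divisors}, the same is true of the exponents with which the primes of $f_\Lambda s$ divide $q$. This completes the level.

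We may fix the dyadic sizes of all the $f_\Lambda$ in advance, in $T^{o(1)}$ ways. By \eqref{eq:costly}, their product is $O(T^{1+3\eps}/V)$. Altogether there are $O(T^{O(\eps)}(T/V)^\theta)$ possibilities for $q$, and $\eps$ was arbitrary.
\end{proof}

\section{The inverse theorem}\label{sec:inverse}

The proof of Theorem \ref{thm:inverse} has two parts. A third moment estimate shows that a popular denominator is essentially a combination of two powers of $b$. The gaps of $K$ then restrict the ratio of the two coefficients.

\subsection{A third moment}
Following \cite[\S4]{CVY}, put
\[
\Phi(x)=\frac1{|D|}\Big|\sum_{d\in D}e(dx)\Big|,\qquad S_L(x)=\prod_{j=0}^{L-1}\Phi(b^jx)=\frac1{|D|^L}\Big|\sum_{W\in\cW_L}e(Wx)\Big|.
\]
Then $|\hat\nu(x)|=\prod_{j\ge1}\Phi(x/b^j)$. Also $\Phi(x)\le1$, with equality only when $\Delta x\in\Z$.

\begin{lem}\label{lem:cubic}
There is $\delta_0>0$ such that, if $U=b^L$ and $X\subset\T$ is $1/(4bU)$-separated, then
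\[
\sum_{x\in X}S_L(x)^3\ll U^{1-\kappa-\delta_0}.
\]
\end{lem}

\begin{proof}
Fix $l$ with $b^{(1-\kappa)l}>b$. By Parseval's identity,
\[
\sum_{i<b^l}S_l(x+i/b^l)^2=b^{(1-\kappa)l}
\]
for every $x$. Fewer than $b$ terms equal $1$, so some term lies strictly between $0$ and $1$. By compactness, the sum of the cubes is at most $b^{(1-\kappa-\delta_0)l}$ for some $\delta_0>0$.

Since $S_{L+l}(x)=S_l(x)S_L(b^lx)$, we get $\int S_{L+l}^3\le b^{-(\kappa+\delta_0)l}\int S_L^3$. Hence $\int S_L^3\ll U^{-\kappa-\delta_0}$. Now $S_L$ is the modulus of a trigonometric polynomial of degree less than $U$. By the inequalities of H\"older and Bernstein,
\[
\sum_{x\in X}S_L(x)^3\ll U\int_\T S_L^3+\int_\T|(S_L^3)'|\ll U\int_\T S_L^3.\qedhere
\]
\end{proof}

In the next statement, $q$ need not be coprime to $b$.

\begin{prop}\label{prop:two}
Let $q\in\N$, $\beta\in\R$ and $E\ge2$. Suppose that at least $q^\kappa/E$ points $x\in K$ satisfy $qx\equiv\beta\pmod1$. Then
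\[
vq=c_1b^{t_1}+c_2b^{t_2}
\]
for some integers with $t_1\ge t_2\ge0$, $v\ge1$ and $v,|c_1|,|c_2|\le E^{O(1)}$.
\end{prop}

\begin{proof}
Let $U=b^L$ with $L\ge1$. The intervals of radius $1/(4qU)$ around the given points are disjoint, so
\[
\nu\{x:\|qx-\beta\|\le1/(4U)\}\gg U^{-\kappa}/E.
\]
Majorising by the Fej\'er kernel gives
\begin{equation}\label{eq:fejer}
\sum_{0\le u<U}|\hat\nu(uq)|\gg U^{1-\kappa}/E.
\end{equation}

Call an integer $t\ge0$ \emph{good} if there are integers $v_t,w_t$ with
\[
1\le v_t\le U,\qquad|v_tq/b^t-w_t|\le1/(4bU),
\]
and \emph{bad} otherwise. If $t$ is bad, then the points $uq/b^t$ with $0\le u<U$ are $1/(4bU)$-separated in $\T$.

Suppose there are three bad integers $\tau_1,\tau_2,\tau_3\ge L$, at mutual distance at least $L$. Then $|\hat\nu(uq)|\le\prod_iS_L(uq/b^{\tau_i})$. By H\"older's inequality and Lemma \ref{lem:cubic}, the left side of \eqref{eq:fejer} is $O(U^{1-\kappa-\delta_0})$. We fix $U\le E^{O(1)}$ large enough for this to be a contradiction. The bad integers $t\ge L$ are then covered by two blocks of $L$ consecutive integers.

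For good $t$ put $q_t=b^tw_t/v_t$, so that $|q_t-q|\le b^t$. If $t$ and $t+1$ are both good, then
\[
\Big|\frac{w_t}{v_t}-\frac{bw_{t+1}}{v_{t+1}}\Big|\le\frac1{4bUv_t}+\frac1{4Uv_{t+1}}<\frac1{v_tv_{t+1}},
\]
and so $q_t=q_{t+1}$. If $t\le L$ is good, as $t=0$ is, then $|v_tq-w_tb^t|<1$, and so $q_t=q$. All large $t$ are good, with $q_t=0$.

It follows that $q$ is a sum of at most two differences $q_t-q_{t'}$, with $t,t'$ good and $0<t'-t\le3L$. Each difference is $b^t$ times a rational of denominator at most $U^2$ and modulus at most $2U^3$. Clearing denominators completes the proof.
\end{proof}

The following consequence will handle preperiods in composite bases. For $s\mid b^\infty$, let $j(s)$ be least with $s\mid b^{j(s)}$, and put $f(s)=b^{j(s)}/s$.

\begin{lem}\label{lem:smooth}
For $s\mid b^\infty$ and $\beta\in\R$, there are $O(s^\kappa f(s)^{-c})$ points $x\in K$ with $sx\equiv\beta\pmod 1$.
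\end{lem}

\begin{proof}
The number of points is $O(s^\kappa)$. Suppose it is at least $s^\kappa/E$ with $E\ge2$. It suffices to show that $f(s)\le E^{O(1)}$.

Apply Proposition \ref{prop:two} with $q=s$. If $c_1c_2=0$ or $2^{t_1-t_2}\le|c_2|$, then $vs=c'b^t$ with $1\le c'\le E^{O(1)}$. Otherwise each $p\mid b$ divides $vs$ and $c_2b^{t_2}$ to the same power, and we put $t=t_2$. In either case, for each $p\mid b$, the exponents of $p$ in $s$ and in $b^t$ differ by $O(\log E)$. This gives the claim.
\end{proof}

\subsection{Affine copies of $K$}
We need a quantitative statement about large intersections of $K$ with its affine images. For qualitative results of this kind, see \cite{EKM}.

\begin{prop}\label{prop:affine}
There are $\delta_1>0$ and $N_1\in\N$ such that the following holds for all large $s\in\N$. Let $\phi(x)=\lambda x+\beta$, with $\lambda,\beta\in\R$ and $1\le|\lambda|<b$. Suppose that $X\subset K$ is $b^{-s}$-separated, that $|X|\ge b^{(\kappa-\delta_1)s}$, and that $\phi(X)\subset K$. Then $\lambda$ is within $b^{-s/2}$ of $N_1^{-1}\Z$.
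\end{prop}

\begin{proof}
We choose $\eps$ small, then $B\in\N$ large, then $\delta_1$ small. Fix an expansion over $D$ for every point of $K$. Say that $j\in\{0,\dots,s-3B\}$ is \emph{full} for $x\in X$ if both of the following hold.
\begin{enumerate}[(i)]
\item The digits of $x$ in positions $j+1,\dots,j+B$ are not all equal.
\item Every extension of the first $j$ digits of $x$ by $3B$ digits from $D$ begins the expansion of some point of $X$.
\end{enumerate}

We first show that most $x\in X$ have at most $2\eps s$ non-full positions. Each word of length $s$ begins at most two points of $X$. Split the positions into classes modulo $B$. As $|D|^{1-B}<\eps/4$, Chernoff's bound shows that (i) fails more than $\eps s$ times for only $O(|D|^se^{-cs})$ words.

If (ii) fails more than $\eps s$ times, then it fails at least $\eps s/(3B)$ times in one class modulo $3B$. Generate a word of $X$ in blocks aligned with this class, choosing each block uniformly among those available. A word with that many failures has probability at least $|D|^{-s}(1-|D|^{-3B})^{-\eps s/(3B)}$. So there are $O(|D|^se^{-cs})$ such words.

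The same applies to $\phi(X)$. For $\delta_1$ small, at least half of the points $x\in X$ therefore have the following property: all but $4\eps s$ positions are full both for $x$ in $X$ and for $\phi(x)$ in $\phi(X)$. Let $X^*$ be the set of these points.

Fix a gap $(y_0,y_0')$ of $K$. By \eqref{eq:gaps}, there is $N\in\N$ such that, for all $i\ge0$, every gap of length at least $\frac12(y_0'-y_0)b^{-i}$ has its endpoints in $(Nb^i)^{-1}\Z$. Put $N_1=N(y_0'-y_0)$, and let $\sigma$ be a nearest point of $N_1^{-1}\Z$ to $\lambda$.

Let $j$ be full for both $x$ and $\phi(x)$, and put $i=j+B+1$. Let $(y,y')$ be the copy of $(y_0,y_0')$ in the cylinder of level $i$ of $x$. By (ii), both $y$ and $y'$ are within $b^{-j-3B}$ of $X$. So $\phi(y)$ and $\phi(y')$ are within $b^{1-j-3B}$ of $K$.

The interval $\phi((y,y'))$ lies at distance less than $b^{-j-B}$ from $\phi(x)$ throughout. By (i), its points share their first $j$ digits with $\phi(x)$. By (ii), any point of $K$ in it is within $b^{-j-3B}$ of $\phi(X)$. But $\phi(X)$ does not meet this interval, so any such point is within $b^{-j-3B}$ of an endpoint.

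Thus $K$ has a gap whose endpoints are within $b^{1-j-3B}$ of $\phi(y)$ and $\phi(y')$. With implied constants independent of $B$, we obtain
\[
\|Nb^i\phi(y)\|,\ \|Nb^i\phi(y')\|\ll b^{-2B}.
\]
Subtracting gives $\|N_1\lambda\|\ll b^{-2B}$, so $|\lambda-\sigma|\ll b^{-2B}$. Define $\psi(t)=NN_1(\phi(t)-\sigma t)$. Since $Nb^iy\in\Z$ and $|x-y|\le b^{-i}$, we have
\[
\|b^i\psi(x)\|\le\|b^i\psi(y)\|+NN_1|\lambda-\sigma|\ll b^{-2B}.
\]
As $B$ is large, the balanced digit of $\psi(x)$ in position $i$ vanishes.

Hence $w_s(\psi(x))\le5\eps s$ for all $x\in X^*$. For $\eps$ small, the first $s$ balanced digits of $\psi(x)$ then take at most $b^{\kappa s/4}$ values. The slope of $\psi$ has modulus less than $1/2$. If $|\lambda-\sigma|>b^{-s/2}$, then points of $X^*$ giving the same digits are within $b^{-s/2}$ of one another, so there are $O(b^{\kappa s/2})$ of them. This yields $|X^*|\ll b^{3\kappa s/4}$, a contradiction when $\delta_1<\kappa/4$.
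\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:inverse}]
Let $\delta$ be small, and apply Proposition \ref{prop:two} with $E=q^\delta$. As $q$ is coprime to $b$, we have $b^{t_2}\mid v$. Dividing by $b^{t_2}$ gives
\[
v'q=c_1b^t+c_2,\qquad v',|c_1|,|c_2|\le q^{O(\delta)}.
\]
Neither coefficient vanishes, since otherwise $q$ would divide the other one. Also $b^t=q^{1+O(\delta)}$.

Put $\mu=-c_2/c_1$. For $1\le i\le2bN_1$, choose $e_i\in\Z$ so that $\lambda_i=b^{e_i}\mu^i$ satisfies $1\le|\lambda_i|<b$. Put
\[
m_i=ti+e_i>0,\qquad g_i=|c_1|^ib^{|e_i|}\le q^{O(\delta)}.
\]
Then $g_i\lambda_i\in\Z$. The integer $g_i(b^{m_i}-\lambda_i)$ is a multiple of $(c_1b^t)^i-(-c_2)^i$, and hence of $q$.

For $x\in K$ with denominator $q$, the fractional part $\{b^{m_i}x\}$ lies in $K$. The difference $\{b^{m_i}x\}-\lambda_ix$ is a bounded element of $g_i^{-1}\Z$. It therefore takes a single value $\beta$ for at least $q^{\kappa-O(\delta)}$ points $x$. Proposition \ref{prop:affine}, with $s=\lceil\log_bq\rceil$, places $\lambda_i$ within $q^{-1/2}$ of $N_1^{-1}\Z$. Since $g_i\lambda_i\in\Z$, this forces $\lambda_i\in N_1^{-1}\Z$.

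Two of the $\lambda_i$ must now coincide, so some positive power of $\mu$ lies in $b^\Z$. The same is then true of the rational $\lambda_1$, whence $\lambda_1\in\cR$. Finally, $g_1(b^{m_1}-\lambda_1)$ is a multiple of $q$ of size $q^{1+O(\delta)}$. Taking $\delta$ small in terms of $\eps$ completes the proof.
\end{proof}

\section{Counting periodic points}\label{sec:periodic}

In this section we prove Theorem \ref{thm:main}(a). By the previous two sections, almost every periodic $x\in K$ satisfies $b^mx\equiv\lambda x+u$ for some $u$ of small denominator. We show that only $u=u_\lambda$ matters, and then compare the points \eqref{eq:xW} with the model.

\subsection{Symmetries}
We use repeatedly that an isometry of a compact metric space into itself is onto.

\begin{lem}\label{lem:primitive}
If $|D|=b-1$, then $K$ is primitive.
\end{lem}

\begin{proof}
Suppose that $\lambda K+u\subset K$ in $\T$, with $\lambda\in\cR$ and $|\lambda|>1$. Some iterate of $x\mapsto\lambda x+u$ has the form $x\mapsto b^ex+u'$. It maps $K$ onto $K+u'\subset K$, so $K+u'=K$, and hence $\lambda K+u=K$.

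Now $\lambda\mid b$, and $D$ meets every residue class modulo $b/|\lambda|$. So $\lambda K$ is invariant under translation by $\lambda/b$, and therefore so is $K$. This translation adds $\lambda$ to the first digit modulo $b$, which can produce the missing digit. This is a contradiction.
\end{proof}

From now on $K$ is primitive.

\begin{lem}\label{lem:translate}
There is $c_1>0$ with the following property. Let $\lambda\in\cR$, $u\in\T$ and $k\in\N$. The number of cylinders of level $k$ containing a point $x$ with $\lambda x+u\in K$ modulo $1$ is
\[
\ll|D|^k\cdot\begin{cases}\exp(-c_1w_k(u-u_\lambda)),&\lambda\in\cS,\\ \exp(-c_1k),&\lambda\notin\cS.\end{cases}
\]
\end{lem}

\begin{proof}
Let $\mathcal U=\{u'\in\T:\lambda K+u'\subset K\}$. If $|\lambda|>1$, then $\mathcal U$ is empty, by primitivity.

Let $\lambda=\pm1$ and $u'\in\mathcal U$. The map $x\mapsto\lambda x+u'$ permutes the arcs of $\T\setminus K$, and in particular the finitely many longest ones. So $\mathcal U$ is finite. By \eqref{eq:gaps}, the left endpoints of these arcs are congruent to $\max K$ modulo $\Z[1/b]$, and the right endpoints to $\min K$. Hence $\mathcal U\subset u_\lambda+b^{-l}\Z$ for some $l$. Moreover $b\,\mathcal U\subset\mathcal U$ and $bu_\lambda\equiv u_\lambda$. So if $\mathcal U$ is non-empty, then it contains $u_\lambda$, and $\lambda\in\cS$.

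Let $\mathcal V=\T$ if $\lambda\notin\cS$, and otherwise let
\[
\mathcal V=\{u'\in\T:\|b^l(u'-u_\lambda)\|\ge1/(2b)\}.
\]
This set is compact and disjoint from $\mathcal U$. So there is $B$ such that, for each $u'\in\mathcal V$, some cylinder of level $B$ contains no $x$ with $\lambda x+u'\in K$.

If $x$ and $\lambda x+u$ lie in $K$, then so do $b^tx$ and $\lambda b^tx+b^tu$. Thus each $t$ with $b^tu\in\mathcal V$ forbids a word in the positions $t+1,\dots,t+B$ of $x$. For $\lambda\notin\cS$ this applies to every $t$. For $\lambda\in\cS$ it applies whenever $u-u_\lambda$ has a non-zero balanced digit in position $t+l$. Taking a maximal $B$-separated set of such $t\le k-B$ proves the lemma.
\end{proof}

\subsection{Congruences}
Decreasing $c_1$ if necessary, we also have
\begin{equation}\label{eq:decay}
S_k(z)\le\exp(-c_1w_k(\Delta z))\qquad(z\in\T).
\end{equation}
Define
\[
\Sigma_k(V)=\sum_z\exp(-c_1w_k(z)),
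\]
where $z$ runs over the non-zero periodic points of $\T$ with $\den(z)\le V$. The next two lemmata are close to known results on integers with missing digits in residue classes \cite{EMS,Kon}.

\begin{lem}\label{lem:Sigma}
Let $\zeta>0$ and $V\ge2$.
\begin{enumerate}[(a)]
\item If $k/\log V$ is large enough in terms of $\zeta$, then $1+\Sigma_k(V)\ll V^\zeta$.
\item If $k$ is large and $\log V\le k^{1-\zeta}$, then $\Sigma_k(V)\ll\exp(-ck/\log V)$.
\end{enumerate}
\end{lem}

\begin{proof}
Let $l$ be least with $b^l>V^2$, and put $J=\lfloor k/l\rfloor$. We have $w_k(z)\ge\sum_{i<J}w_l(b^{il}z)$, and multiplication by $b$ permutes the points $z$. Their first $l$ balanced digits form distinct non-zero strings. By H\"older's inequality,
\[
\Sigma_k(V)\le\sum_z\exp(-c_1Jw_l(z))\le(1+2be^{-c_1J})^l-1.
\]
Both claims follow.
\end{proof}

Given $k$, let $\bP$ refer to a uniformly random $W\in\cW_k$. Let $\bP'$ denote relative density in the residue class modulo $\Delta$ that contains $\cW_k$.

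\begin{lem}\label{lem:cong}
Let $f$ be coprime to $b$, and let $\mathcal C$ be a residue class modulo $f$. Either $\bP(\mathcal C)=\bP'(\mathcal C)=0$, or $1/f\le\bP'(\mathcal C)\le\Delta/f$. In both cases,
\[
|\bP(\mathcal C)-\bP'(\mathcal C)|\le\Delta\,\Sigma_k(f)\,\bP'(\mathcal C).
\]
If $f\le2b^k$, then also $\bP(\mathcal C)\ll f^{-\kappa}$.
\end{lem}

\begin{proof}
The first claim is clear. For the second, expand the indicator of $\mathcal C$ in the characters $e(zW)$ with $z\in G_f$. If $\Delta z=0$, then the two means of the character agree. Otherwise its $\bP'$-mean vanishes, and its $\bP$-mean has modulus $S_k(z)$. By \eqref{eq:decay}, the two probabilities differ by at most $\Delta\Sigma_k(f)/f$.

For the last claim, fix all but the last $\lfloor\log_bf\rfloor$ digits of $W$. At most one completion lies in $\mathcal C$.
\end{proof}

\subsection{The model}
Fix $\zeta>0$ so small that $3\zeta<\min\{\kappa,1-\kappa\}$ and
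\[
\Theta:=\max\{2\kappa-1,0\}+8\zeta<1-3\zeta.
\]
For $m\in\N$ and $\lambda\in\cS$, we write
\[
N=b^m-\lambda,\qquad g_0=\den(u_\lambda),\qquad\cG=\cG(W)=\gcd\big(N,g_0(W+u_\lambda)\big).
\]
Then $\den(x_W)=g_0N/\cG$, so
\begin{equation}\label{eq:pi}
\pi_{m,\lambda}(T)=\bP'(\cG\ge Y),\qquad Y=g_0N/T.
\end{equation}
For $f\mid N$, the condition $f\mid\cG$ is either impossible or defines one residue class modulo $f$. If $f$ has no prime factor up to $b$, then $\bP'(f\mid\cG)=1/f$.

\begin{lem}\label{lem:model}
For $m\ge2$, the following hold.
\begin{enumerate}[(a)]
\item We have $\sum_{v\mid N}v^{\kappa-1+3\zeta}\ll\exp(m^\Theta)$.
\item The part of $N$ composed of primes up to $b$ is at most $m^{O(1)}$.
\item We have $\sum_{v\mid N,\,v\ge Y}\bP'(v\mid\cG)\le m^{O(1)}\pi_{m,\lambda}(T)$.
\end{enumerate}
\end{lem}

\begin{proof}
Each $p\mid N$ has order $d\mid2m$. There are $O(d)$ primes of order $d$, all congruent to $1$ modulo $d$. So the logarithm of the sum in (a) is
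\[
\ll\sum_{d\mid2m}\sum_{i\ll d}(id)^{\kappa-1+3\zeta}\ll\sum_{d\mid2m}d^{2\kappa-1+6\zeta}\ll m^{\Theta-\zeta}.
\]
Part (b) holds because, for a fixed prime $p$, the largest power of $p$ dividing $b^{2m}-1$ is $O(m)$.

For (c), note that the exponents of different primes in $\cG$ are independent under $\bP'$. Given that $v\mid\cG$, the quotient $\cG/v$ has no prime factor above $b$ with probability at least $\varphi(N)/N\gg1/m$. By (b), each value of $\cG$ arises in this way from at most $m^{O(1)}$ divisors $v$. Now use \eqref{eq:pi}.
\end{proof}

By \eqref{eq:pi} and part (a),
\begin{equation}\label{eq:tail}
|D|^m\pi_{m,\lambda}(T)\ll b^{\kappa m}\sum_{\substack{v\mid N\\ v\ge N/T}}\frac1v\ll T^\kappa(T/b^m)^\zeta\exp(m^\Theta).
\end{equation}
We use this for $b^m>T$. For $b^m\le T$ we have $\pi_{m,\lambda}(T)\le\pi_{m,1}(T)=1$. It follows that, for $T\ge b$,
\begin{equation}\label{eq:Msize}
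T^\kappa\ll M(T)\ll T^\kappa\exp((\log T)^\Theta).
\end{equation}

\subsection{Completing the proof}

\begin{proof}[Proof of Theorem \ref{thm:main}(a)]
Let $\eps$ be small in terms of $K$ and $\zeta$. Put $n=\log T$ and
\[
V_0=\exp(n^\zeta),\qquad V_1=\exp(n^{\Theta+\zeta}),\qquad V_2=\exp(n^{\Theta+2\zeta}).
\]
An error is \emph{acceptable} if it is $O(M(T)\exp(-n^c))$. By \eqref{eq:Msize}, this includes any error that is $O(T^\kappa\exp(-n^c))$.

\emph{Step 1: applying the inverse theorem.}
Let $\delta$ be small in terms of $\eps$. By \eqref{eq:unpopular}, we need only count points $x$ whose denominator $q\le T$ has $\rho(q)>T^{\kappa-\delta}$. Then $q\ge T^{1-\eps/3}$. Theorem \ref{thm:inverse}, applied with $\eps/3$, provides $\lambda\in\cR$, $m\in\N$ and coprime $g,v$ with
\[
q=\frac{g(b^m-\lambda)}v,\qquad g,v\le T^\eps,\qquad T^{1-\eps}\le b^m\le T^{1+\eps}.
\]
The point $u=(b^m-\lambda)x\in\T$ is periodic with denominator $g$, and $\lambda x+u=b^mx$ lies in $K$ modulo $1$.

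For given $m,\lambda,u$, each cylinder of level $m$ contains $O(1)$ such points $x$. By Lemma \ref{lem:translate}, the values $\lambda\notin\cS$ contribute $O(nT^{2\eps}T^{(1+\eps)\kappa-c})$, with $c$ independent of $\eps$. This is acceptable, so we assume $\lambda\in\cS$.

\emph{Step 2: reduction to $u=u_\lambda$.}
Fix $m,\lambda,u,v$, and let $W\in\cW_m$ be formed by the first $m$ digits of $x$. Then $Nx=W+\tilde u$, where $\tilde u$ is one of $O(1)$ lifts of $u$ to $\R$. Since $qx=g(W+\tilde u)/v$ is an integer, $W$ lies in one class modulo $v$ for each $\tilde u$.

Let $k=\lfloor m/2\rfloor$. Apply Lemma \ref{lem:translate} to the first $k$ digits of $W$, and Lemma \ref{lem:cong} to the last $k$. The number of points $x$ is
\begin{equation}\label{eq:class}
\ll b^{\kappa m}\exp(-c_1w_k(u-u_\lambda))\,\frac{1+\Sigma_k(v)}v.
\end{equation}
Since $b^m\ll Tv/g$, Lemma \ref{lem:Sigma}(a) bounds this by
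\begin{equation}\label{eq:class2}
\ll T^\kappa g^{-\kappa}\exp(-c_1w_k(u-u_\lambda))\,v^{\kappa-1+\zeta}.
\end{equation}

For $G\le T^\eps$, the sum of the exponential factor over all $u$ with $g\le G$ is at most $1+\Sigma_k(bG)\ll G^\zeta$. By \eqref{eq:class2} and Lemma \ref{lem:model}(a), the terms with $\max\{g,v\}>V_1$ contribute
\[
\ll T^\kappa\exp(O(n^\Theta))V_1^{-\zeta},
\]
which is acceptable. So we may assume $g,v\le V_1$. Then
\begin{equation}\label{eq:range}
T^{1-\eps}\le b^m\le2TV_1.
\end{equation}

Now suppose that $u\ne u_\lambda$ in $\T$. By \eqref{eq:class2} and Lemma \ref{lem:Sigma}(b), the terms with $g\le V_0$ contribute $\ll T^\kappa\exp(O(n^\Theta)-cn^{1-\zeta})$, which is acceptable. By \eqref{eq:class} and Lemma \ref{lem:Sigma}(b), the terms with $V_0<g\le V_1$ contribute
\[
\ll\exp(-n^\zeta)\sum_{m,\lambda}b^{\kappa m}\sum_{\substack{v\mid N\\ v\ge V_0N/T}}\frac1v.
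\]
Remove from $v$ its prime factors up to $b$. By Lemma \ref{lem:model}(b), the remaining part $v'$ is at least $Y$, and it satisfies $\bP'(v'\mid\cG)=1/v'$. By Lemma \ref{lem:model}(c), the inner sum is at most $n^{O(1)}\pi_{m,\lambda}(T)$. This contribution is therefore acceptable too.

\emph{Step 3: comparison with the model.}
Suppose that $u=u_\lambda$. Then $b^mx-W$ and $\lambda x+u_\lambda$ are non-integral points of $[0,1]$ that agree modulo $1$. They are equal, so $x=x_W$. Conversely, every $x_W$ is a periodic point of $K$.

If a point arises from two different pairs $(m,\lambda)$ and $(m',\lambda')$ in the range \eqref{eq:range}, with $m\le m'$, then its denominator divides $(b-1)(\lambda b^{m'-m}-\lambda')\ne0$. There are $O(T^{4\eps})$ such points, each arising $O(n)$ times. Thus, up to an acceptable error,
\[
\cP_K(T)=\sum_{\lambda\in\cS}\sum_m|D|^m\,\bP(\cG\ge Y),
\]
where $m$ runs over \eqref{eq:range} and $W$ is uniform in $\cW_m$.

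By M\"obius inversion,
\[
|\bP(\cG\ge Y)-\bP'(\cG\ge Y)|\le\sum_{\substack{v\mid N\\ v\ge Y}}\ \sum_{\substack{f\mid N\\ v\mid f}}\big|\bP(f\mid\cG)-\bP'(f\mid\cG)\big|.
\]
We split according to the size of $f$, and use Lemmata \ref{lem:Sigma}--\ref{lem:model}.
\begin{itemize}
\item If $f\le V_2$, then the summand is
\[
\ll\exp(-n^\zeta)\,\bP'(f\mid\cG)\ll\exp(-n^\zeta)\,(v/f)\,\bP'(v\mid\cG).
\]
These terms total at most $\exp(-n^\zeta)n^{O(1)}\pi_{m,\lambda}(T)$.
\item If $V_2<f\le T^\eps$, then the summand is $O(f^{-1+\zeta})$, and $f$ has $O(f^\zeta)$ divisors $v$. These terms total at most $V_2^{-\kappa}\exp(O(n^\Theta))$.
\item If $f>T^\eps$, then the summand is $O(T^{-\eps\kappa})$, and there are $T^{o(1)}$ pairs $(v,f)$.
\end{itemize}
Since $|D|^m\ll(TV_1)^\kappa$, all three ranges give acceptable errors.

We may therefore replace $\bP(\cG\ge Y)$ by $\pi_{m,\lambda}(T)$. The terms of $M(T)$ with $b^m<T^{1-\eps}$ total $O(T^{\kappa(1-\eps)})$, and those with $b^m>2TV_1$ are acceptable by \eqref{eq:tail}. The proof is complete.
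\end{proof}

\section{From periodic points to all rationals}\label{sec:all}

We keep the hypotheses of Theorem \ref{thm:main}. We first record that the periodic points equidistribute.

\begin{lem}\label{lem:equi}
Fix $J\in\N$, and let $y$ be a uniformly random non-integral periodic point of $K$ with $\den(y)\le T$. As $T\to\infty$, the law of any $J$ consecutive digits of $y$ tends to the uniform law on $D^J$, uniformly in their position.
\end{lem}

\begin{proof}
Let $\delta>0$. By \eqref{eq:unpopular}, with probability $1-o(1)$ the denominator $q$ of $y$ has $\rho(q)>T^{\kappa-\delta}$. Condition on such a $q$. The digits of $y$ then form a stationary process, and the first $k=\lceil\log_bT\rceil+1$ of them determine $y$. By subadditivity, any $J$ consecutive digits have entropy at least $(\kappa-\delta)(\log T)/\lceil k/J\rceil$. This is within $O(J\delta)+o(1)$ of the maximum $J\log|D|$, and $\delta$ is arbitrary.
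\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}(b)]
Modulo $1$, each rational $x\in K$ is uniquely the sum of a periodic $y$ and a fraction with denominator $s\mid b^\infty$. Then $\den(x)=s\den(y)$. Also $y\equiv b^jx$ for a suitable $j$, so $y\in K$. Let $n_s(y)$ be the number of $x\in K$ with given $s$ and $y$. Then
\[
\cN_K(T)=\sum_{s\mid b^\infty}\ \sum_{\den(y)\le T/s}n_s(y).
\]
By Lemma \ref{lem:smooth}, we have $n_s(y)\ll s^\kappa f(s)^{-c}$. The same bound holds for $\alpha(s)$, on applying the lemma to the points $(W+\min K)/b^{j(s)}$ for each $W'$.

Put
\[
\cM(T)=\sum_{j\ge0}b^{\kappa j}M(T/b^j).
\]
By \eqref{eq:Msize}, we have $\cM(T)\gg T^\kappa\log T$. As $M$ is non-decreasing, for each $f$ we have $\sum_{f(s)=f}s^\kappa M(T/s)\ll\cM(T)$. The series $\sum_{f\mid b^\infty}f^{-c}$ converges. Moreover $\sum_{j(s)=j}\alpha(s)=|D|^j-|D|^{j-1}$ for $j\ge1$. Hence
\begin{equation}\label{eq:order}
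\sum_s\alpha(s)M(T/s)\asymp\cM(T).
\end{equation}

Let $F$ be large, and let $G$ be large in terms of $F$. The terms with $y=0$ or $T/s\le G$ contribute $O_G(T^\kappa)=o(\cM(T))$ to either side of the claimed formula. By part (a), the other terms with $f(s)>F$ contribute $O(F^{-c}\cM(T))$.

For the remaining terms, let $j=j(s)$, and let $W'$ be formed by the first $j$ digits of $y$. The points $x$ in question share all later digits with $y$, so
\[
n_s(y)=\#\{W\in\cW_j:\gcd(W-W',b^j)=f(s)\}.
\]
This depends only on the last $O_F(1)$ digits of $W'$, and its mean over $W'\in\cW_j$ is $\alpha(s)$. By Lemma \ref{lem:equi} and part (a),
\[
\sum_{1<\den(y)\le T/s}n_s(y)=\big(\alpha(s)+O(F^{-2}s^\kappa)\big)M(T/s),
\]
since $G$ is large. These errors total $O(\cM(T)/F)$. Letting $T\to\infty$ and then $F\to\infty$ completes the proof.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:cantor}]
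Here $\Delta=2$, $\cS=\{1,-1\}$ and $u_{-1}=1$. In the model, the numerator of \eqref{eq:xW} is a random even residue modulo $3^m-1$ when $\lambda=1$. It is a random odd residue modulo $3^m+1$ when $\lambda=-1$. Hence $M(T)=\sum_{q\le T}a(q)\varphi(q)$. Now apply Theorem \ref{thm:main}, noting that $\sum_{j\le J}\alpha(3^j)=2^J$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor}]
By \eqref{eq:order}, we have $\cN_K(T)\asymp\cM(T)$. The upper bound follows from \eqref{eq:Msize}, since $\zeta$ can be taken arbitrarily small.

For the lower bound, keep only the terms of $\cM(T)$ with $\lambda=1$ and a single $m$ with $b^m\le T$. Writing $\E'$ for the mean under $\bP'$, we get
\[
\cM(T)\gg b^{\kappa m}\,\E'\big((T\cG/N)^\kappa\big)\gg T^\kappa\prod_{\substack{p\mid b^m-1\\ p>b}}\Big(1+\frac{p^\kappa-1}p\Big).
\]
Let $z=\frac15\log\log T$, and let $m$ be the product, over the primes $r\le z$, of the largest power of $r$ not exceeding $z^3$. Then $\log m\le4z$, so $b^m\le T$ for large $T$.

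Baker and Harman \cite{BH} proved that, for large $P$, there are at least $P/(\log P)^{O(1)}$ primes $p\le P$ such that $p-1$ has no prime factor above $P^{0.2961}$. Take $P=z^3$. For these primes $p-1\mid m$, so those exceeding $b$ divide $b^m-1$. The logarithm of the product above is therefore at least $z^{3\kappa-o(1)}$. Since $3\kappa>3/2$, the lower bound follows.
\end{proof}

\begin{thebibliography}{99}

\bibitem{BH} R. C. Baker and G. Harman, \emph{Shifted primes without large prime factors}, Acta Arith. \textbf{83} (1998), 331--361.

\bibitem{BHZ} T. B\'enard, W. He and H. Zhang, \emph{Khintchine dichotomy for self-similar measures}, arXiv:2409.08061.

\bibitem{Bou} J. Bourgain, \emph{Exponential sum estimates over subgroups of $\Z_q^*$, $q$ arbitrary}, J. Anal. Math. \textbf{97} (2005), 317--355.

\bibitem{BGK} J. Bourgain, A. A. Glibichuk and S. V. Konyagin, \emph{Estimates for the number of sums and products and for exponential sums in fields of prime order}, J. London Math. Soc. (2) \textbf{73} (2006), 380--398.

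\bibitem{BFR} R. Broderick, L. Fishman and A. Reich, \emph{Intrinsic approximation on Cantor-like sets, a problem of Mahler}, Mosc. J. Comb. Number Theory \textbf{1} (2011).

\bibitem{Chen} S. Chen, \emph{The Hausdorff dimension of the intersection of $\psi$-well approximable numbers and self-similar sets}, arXiv:2510.17096.

\bibitem{CVY} S. Chow, P. P. Varj\'u and H. Yu, \emph{Counting rationals and diophantine approximation in missing-digit Cantor sets}, arXiv:2402.18395.

\bibitem{CDG} F. R. K. Chung, P. Diaconis and R. L. Graham, \emph{Random walks arising in random number generation}, Ann. Probab. \textbf{15} (1987), 1148--1165.

\bibitem{Dav} E. Daviaud, \emph{Intrinsic Diophantine approximation by rationals of height with a bounded number of distinct prime factors}, arXiv:2602.02379.

\bibitem{EV} S. Eberhard and P. P. Varj\'u, \emph{Mixing time of the Chung--Diaconis--Graham random process}, Probab. Theory Related Fields \textbf{179} (2021), 317--344.

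\bibitem{EKM} M. Elekes, T. Keleti and A. M\'ath\'e, \emph{Self-similar and self-affine sets: measure of the intersection of two copies}, Ergodic Theory Dynam. Systems \textbf{30} (2010), 399--440.

\bibitem{EMS} P. Erd\H os, C. Mauduit and A. S\'ark\"ozy, \emph{On arithmetic properties of integers with missing digits I: distribution in residue classes}, J. Number Theory \textbf{70} (1998), 99--120.

\bibitem{HL} Y. He and L. Liao, \emph{Hausdorff dimension of $\tau$-approximable points on self-similar sets in $\R^d$}, arXiv:2608.15686.

\bibitem{Hoc} M. Hochman, \emph{On self-similar sets with overlaps and inverse theorems for entropy}, Ann. of Math. (2) \textbf{180} (2014), 773--822.

\bibitem{Kon} S. Konyagin, \emph{Arithmetic properties of integers with missing digits: distribution in residue classes}, Period. Math. Hungar. \textbf{42} (2001), 145--162.

\bibitem{LMP} E. Lindenstrauss, D. Meiri and Y. Peres, \emph{Entropy of convolutions on the circle}, Ann. of Math. (2) \textbf{149} (1999), 871--904.

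\bibitem{RSTW} A. D. Rahm, N. Solomon, T. Trauthwein and B. Weiss, \emph{The distribution of rational numbers on Cantor's middle thirds set}, Unif. Distrib. Theory \textbf{15} (2020), no.~2, 73--92.

\bibitem{Sch} J. Schleischitz, \emph{On intrinsic and extrinsic rational approximation to Cantor sets}, Ergodic Theory Dynam. Systems \textbf{41} (2021), 1560--1589.

\bibitem{Zyg} A. Zygmund, \emph{Trigonometric series}, third edition, Cambridge University Press, 2002.

\end{thebibliography}

\end{document}
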